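\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Embeddings of smooth affine rational surfaces in affine four-space}
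\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth affine rational surface over an algebraically closed field is isomorphic to a closed subvariety of $\A^4$. This is one dimension below the bound for arbitrary smooth affine surfaces, and it is optimal. It follows that every such surface is defined by the $2\times2$ minors of a $2\times3$ matrix of polynomials in four variables, and by two equations when its canonical sheaf is trivial. These results apply in particular to the complements of plane curves and to all $\Q$-homology planes.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{embedding dimension} of an affine variety $X$ over an algebraically closed field $k$ is the least integer $n$ for which there is a closed embedding $X\hookrightarrow\A^n$. Equivalently, it is the least number of generators of the $k$-algebra $\OO(X)$. By results of Holme \cite{Ho}, Kaliman \cite{Ka} and Srinivas \cite{Sr}, it is at most $2d+1$ when $X$ is smooth of dimension $d$. Bloch, Murthy and Szpiro \cite{BMS} showed that this bound is attained. For a surface, the obstruction is the zero-cycle
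\[
s_2(X)=c_1(T_X)^2-c_2(T_X)\in\CH_0(X).
\]
If $X$ is closed in $\A^4$, this class is the second Chern class of the normal bundle, and it vanishes by the self-intersection formula.

On a smooth affine rational surface the group $\CH_0(X)$ is zero, so one may ask whether all these surfaces embed in $\A^4$. The corresponding fact for curves, that smooth affine rational curves embed in $\A^2$, is elementary (see e.g.\ \cite{BFP}). Over $\C$, a proper holomorphic embedding in $\C^4$ exists by the theorem of Eliashberg and Gromov \cite{EG}. Algebraic embeddings of small codimension have been found for special classes: for instance, the contractible surfaces of logarithmic Kodaira dimension one are hypersurfaces in $\C^3$ \cite{KML}. The projective analogue of the question has a negative answer, since the smooth rational surfaces in $\PP^4_{\C}$ form finitely many families \cite{EP}. We are not aware of a published bound better than five for all smooth affine rational surfaces, or even for all complements of plane curves. Here we answer the question, with no restriction on the boundary of the surface or on the characteristic of $k$ (theorem \ref{MainThm}).

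\begin{thm}
Every smooth affine rational surface over an algebraically closed field admits a closed embedding in $\A^4$.
\end{thm}

In section 1 we study birational morphisms from an affine surface to $\PP^2$. Quadratic transformations with two base points on the boundary allow us to remove all infinitely near points, and we obtain the following description (theorem \ref{ModelThm}).

\begin{thm}
Every smooth affine rational surface is isomorphic to an open subset of the blow-up of $\PP^2$ at finitely many distinct points.
\end{thm}

\noindent The affine coordinates $u,v$ of the plane then separate the points of $X$ outside finitely many disjoint smooth rational curves. However, they have poles along the preimage $P$ of the line at infinity. In section 2 we show that these poles can be removed, without losing injectivity, when there is a finite morphism $(t,w):X\to\A^2$ such that $P$ is a connected component of the fiber $t=0$ and $u$ does not vanish on the rest of this fiber. In section 3 we construct such a morphism.

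Two ingredients of this argument are classical. We get properness from a finite morphism which is kept fixed, as in \cite{EG} and in the work of Feller and van Santen \cite{FvS}. We change the other coordinates one at a time by triangular automorphisms, as in the uniqueness theorems for embeddings in \cite{Ka,Sr}. The new point is that our automorphisms have poles along $t=0$ and act differently on the two parts of this fiber.

In section 4 we turn to the equations of the embedded surfaces. Serre's construction \cite{Se} and a theorem of Murthy \cite{Mu} give the following consequence (theorem \ref{EquationThm}).

\begin{thm}
Every smooth affine rational surface $X$ is isomorphic to the subscheme of $\A^4$ defined by the $2\times2$ minors of a $2\times3$ matrix of polynomials. It is isomorphic to a complete intersection of two hypersurfaces in $\A^4$ if and only if its canonical sheaf $\omega_X$ is trivial.
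\end{thm}

\noindent In particular, every smooth contractible complex surface is a complete intersection in $\C^4$. We also find that the complement of an irreducible plane curve of degree $d\neq1,3$ has embedding dimension exactly four, and that the degrees of four generators can be bounded in terms of $d$ alone (corollary \ref{PlaneCurveCor}).

\section{Plane models of affine rational surfaces}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic, surfaces are irreducible and reduced, and points are closed points. In this section $X$ denotes a smooth affine rational surface over $k$. Our aim is the following statement.

\begin{thm}\label{ModelThm}
There exist distinct points $p_1,\ldots,p_m\in\PP^2$, $m\geq0$, and an open embedding of $X$ in the blow-up of $\PP^2$ at these points, such that $X$ meets every exceptional curve and the induced morphism $X\to\PP^2$ is not surjective.
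\end{thm}

\subsection{Contracted curves and boundary curves}

\begin{para}\label{Heights}
Let $\varphi:X\to S$ be a birational morphism to a smooth projective surface. By resolving the indeterminacies of $\varphi$ on a smooth projective completion of $X$, we find a smooth projective completion $Y$ of $X$ to which $\varphi$ extends. The extension $Y\to S$ is a composition of blow-ups of points. So there are only finitely many \emph{contracted curves}, that is, closed irreducible curves $E\subset X$ such that $\varphi(E)$ is a point. We call their images the \emph{special points} of $\varphi$. If $p$ is special, then $Y\to S$ factors through the blow-up of $p$ by \cite[V.5.3]{Ha}. Consequently, $\varphi$ lifts to the blow-up of $S$ at any finite set of points, each of which is special or lies outside $\varphi(X)$.

Given a contracted curve $E$, blow up the center of the valuation $\mathrm{ord}_E$ on $S$, then its center on the new surface, and so on until the center is a curve. The number of blow-ups performed is the \emph{height} $\hgt_\varphi(E)\geq1$ of $E$. It depends only on a neighborhood of $\varphi(E)$ in $S$. A special point is \emph{deep} if it is the image of a curve of height at least $2$. We put
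\[
c(\varphi)=\sum_{E}\bigl(\hgt_\varphi(E)-1\bigr),
\]
where $E$ runs over the contracted curves.
\end{para}

\begin{defn}
A \emph{plane model} of $X$ is a birational morphism $\varphi:X\to\PP^2$. A \emph{boundary curve} of $\varphi$ is a closed irreducible curve $C\subset\PP^2$ such that $C\cap\varphi(X)$ is finite.
\end{defn}

\begin{example}
For the surface $x^2z=y(y-1)$ in $\A^3$, the map $(x,y,z)\mapsto[1:x:y]$ is a plane model. Its boundary curves are the line at infinity and the line $x=0$. It contracts the two lines $\{x=y=0\}$ and $\{x=y-1=0\}$, both of height $2$.
\end{example}

\begin{lem}\label{LineLemma}
There is a plane model of $X$ having a line as a boundary curve.
\end{lem}

\begin{proof}
Let $Y$ be a smooth projective completion of $X$. After blowing up a point of $Y\setminus X$, we have a birational morphism from $Y$ to a Hirzebruch surface $\F_n$. Let $\psi:X\to\F_n$ be its restriction. The morphism $Y\to\F_n$ is an isomorphism over a general fiber of the ruling, and $X$ contains no complete curve. So there is a point $q\in\F_n\setminus\psi(X)$.

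The elementary transformation centered at $q$ is regular on $\F_n\setminus\{q\}$, and the image of this open set meets the new fiber in a single point. After composing $\psi$ with it, we may assume that some fiber $\Phi$ meets $\psi(X)$ in at most one point. If $n\neq1$, we perform another elementary transformation, centered at a point of $\Phi\setminus\psi(X)$ which we take outside the negative section when $n\geq2$. This replaces $n$ by $|n-1|$, and the new fiber again meets the image of $X$ in at most one point. After finitely many steps we have $n=1$. The contraction $\F_1\to\PP^2$ then gives a plane model for which the image of $\Phi$ is a boundary line.
\end{proof}

\begin{lem}\label{ConicLemma}
There is a plane model of $X$ having a smooth conic as a boundary curve.
\end{lem}

\begin{proof}
Given a line $\ell$ and a point $q\in\ell$, choose coordinates in which $\ell=\{x_0=0\}$ and $q=[0:0:1]$, and set
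\[
\sigma_{q,\ell}:[x_0:x_1:x_2]\mapsto[x_0^2:x_0x_1:x_0x_2+x_1^2].
\]
This map is regular outside $q$ and sends $\ell\setminus\{q\}$ to $q$. On $\PP^2\setminus\ell$ it is the automorphism $(a,b)\mapsto(a,b+a^2)$. Thus it preserves every line through $q$ other than $\ell$, and it transforms every line not through $q$ into a smooth conic. If $\varphi$ is a plane model and $q\notin\varphi(X)$, then $\sigma_{q,\ell}\circ\varphi$ is a plane model. Its boundary curves include $\ell$ and the transforms of the boundary curves of $\varphi$ other than $\ell$.

Now let $\varphi$ have a boundary line $L$. Choose $q\in L\setminus\varphi(X)$ and a line $\ell\neq L$ through $q$. Both $L$ and $\ell$ are boundary curves of $\varphi'=\sigma_{q,\ell}\circ\varphi$. Choose $q'\in\ell$ outside $L\cup\varphi'(X)$. The transform of $L$ by $\sigma_{q',\ell}$ is a boundary conic of $\sigma_{q',\ell}\circ\varphi'$.
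\end{proof}

\subsection{Removal of the deep points}

We adapt M.~Noether's method of separating infinitely near points by quadratic transformations. The two auxiliary base points have to be taken on boundary curves, so that the composite remains a morphism on $X$.

\begin{defn}
A plane model is \emph{admissible} if it has boundary curves $C_1$ and $C_2$, possibly equal, such that $C_1\cup C_2$ is not a line and neither $C_i$ is a line through a deep point.
\end{defn}

\begin{prop}\label{DescentProp}
If $\varphi$ is an admissible plane model with $c(\varphi)>0$, then there is an admissible plane model $\varphi'$ with $c(\varphi')<c(\varphi)$.
\end{prop}

\begin{proof}
Let $p$ be a deep point. We claim that a general pair $(q_1,q_2)\in C_1\times C_2$ has the following properties.

1) The points $q_1$ and $q_2$ are distinct and lie outside $\varphi(X)$.

2) For $i=1,2$, the line $pq_i$ contains no special point except $p$. On the blow-up of $p$, its proper transform avoids the centers of the curves of height at least $2$ contracted to $p$.

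3) The line $q_1q_2$ contains no special point.

\noindent Property 1) is clear. Property 2) excludes finitely many lines through $p$, and $C_i$ is not one of them. Suppose that a point $s$ lies on the line $q_1q_2$ for all pairs of distinct points $q_1\in C_1$, $q_2\in C_2$. Then for every $q_1\in C_1\setminus\{s\}$ the curve $C_2$ is the line $sq_1$. This forces $C_1\cup C_2$ to be a line, contrary to the hypothesis. So 3) holds for a general pair.

By 3), the points $p,q_1,q_2$ are not collinear. Let $Z$ be the blow-up of these three points, let $Q_1,Q_2\subset Z$ be the exceptional curves over $q_1,q_2$, and let $M\subset Z$ be the union of the proper transforms of the lines $pq_1$, $pq_2$ and $q_1q_2$. The three components of $M$ are disjoint $(-1)$-curves, and their contraction is a morphism $\pi:Z\to\PP^2$. By \ref{Heights}, $\varphi$ lifts to a morphism $\tilde\varphi:X\to Z$, whose image does not meet $Q_1\cup Q_2$. We set $\varphi'=\pi\circ\tilde\varphi$.

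The curves contracted by $\tilde\varphi$ are of two kinds. Those which $\varphi$ contracts to a point other than $p$ keep their height. The others are the curves of height at least $2$ which $\varphi$ contracts to $p$, and their height drops by one. Hence $c(\tilde\varphi)<c(\varphi)$. By 2) and 3), no special point of $\tilde\varphi$ lies on $M$, so all these curves have the same height for $\varphi'$ as for $\tilde\varphi$. Any other curve contracted by $\varphi'$ dominates a component of $M$, and so has height $1$. Thus $c(\varphi')=c(\tilde\varphi)$, and every deep point of $\varphi'$ is the image of a point of $\tilde\varphi(X)\setminus M$.

Finally, $L_1=\pi(Q_1)$ and $L_2=\pi(Q_2)$ are distinct lines with $\pi^{-1}(L_i)\subset Q_i\cup M$. Therefore $L_i\cap\varphi'(X)$ is contained in the finite set $\pi(M)$, and $L_i$ contains no deep point of $\varphi'$. So $\varphi'$ is admissible.
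\end{proof}

\begin{proof}[Proof of theorem \ref{ModelThm}]
The model of lemma \ref{ConicLemma} is admissible, with $C_1=C_2$ equal to the conic. By proposition \ref{DescentProp} there is an admissible model $\varphi$ with $c(\varphi)=0$. It is not surjective, since it has a boundary curve. Let $p_1,\ldots,p_m$ be its special points. All contracted curves have height $1$, so the lift of $\varphi$ to the blow-up of these points contracts no curve. This lift is birational and quasi-finite, hence an open embedding by Zariski's Main Theorem. Its image meets every exceptional curve because $p_i\in\varphi(X)$.
\end{proof}

\section{Removing poles along a component of a fiber}

We shall use several times the following standard fact. A finite morphism between $k$-schemes of finite type is a closed embedding if it is injective and unramified, the latter meaning that it is injective on Zariski tangent spaces. The purpose of this section is to establish the next criterion.

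\begin{thm}\label{CriterionThm}
Let $X$ be an affine surface and let $(t,w):X\to\A^2$ be a finite morphism. Suppose that the zero scheme of $t$ is the disjoint union of two closed subschemes $P$ and $R$. Let $u,v$ be regular functions on $X\setminus P$ such that $tu$ and $tv$ extend to regular functions on $X$, and assume the following.

a) The morphism $(t,w,u,v):X\setminus P\to\A^4$ is injective and unramified.

b) The function $u$ has no zero on $R$, and $tu$ has no zero on $P$.

c) The $k$-algebra $\OO(P)$ is generated by the restrictions of $w$ and $tv$.

\noindent Then there exist $u',v'\in\OO(X)$ such that $(t,w,u',v'):X\to\A^4$ is a closed embedding.
\end{thm}

\noindent We first construct $u'$ and $v'$ in the completion of $\OO(X)$ along the fiber $t=0$, and then replace them by regular functions. The scheme $R$ may be nonreduced or empty.

\subsection{The completion along the fiber}

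\begin{para}\label{Completion}
Let $B=\OO(X)$, which is a finite module over $A=k[t,w]$. Its $t$-adic completion $\hat B$ is a finite module over $\hat A=k[w][[t]]$. As $\hat B$ is flat over $B$, the element $t$ is not a zero divisor in $\hat B$. For every $n$, the scheme $\Spec(B/t^nB)$ is the disjoint union of two subschemes supported on $P$ and on $R$. Hence
\[
\hat B=B_P\times B_R,\qquad B_P/tB_P=\OO(P),\qquad B_R/tB_R=\OO(R).
\]
Both factors are $t$-adically complete, so an element of either one is invertible as soon as it is invertible modulo $t$. We put
\[
K=\hat A[t^{-1}],\qquad L=\hat B[t^{-1}]=L_P\times L_R,
\]
where $L_P=B_P[t^{-1}]$ and $L_R=B_R[t^{-1}]$ are finite $K$-algebras. We write $z=(z_P,z_R)$ for an element of $L$, and we let $\varepsilon=(1,0)$.

The functions $u$ and $v$ belong to $B[t^{-1}]$, so they define elements of $L$. Since they are regular near $R$, the components $u_R$ and $v_R$ lie in $B_R$, and they reduce modulo $t$ to $u|_R$ and $v|_R$. By b),
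\begin{equation}\label{Units}
u_R\in B_R^{\times},\qquad tu_P\in B_P^{\times}.
\end{equation}
Let $s=tv_P\in B_P$. By c) we have $B_P=\hat A[s]+tB_P$. Nakayama's lemma gives $B_P=\hat A[s]$, whence
\begin{equation}\label{Monogenic}
L_P=K[s].
\end{equation}
\end{para}

\noindent The next lemma gives conditions under which a single function distinguishes the two parts of the fiber.

\begin{lem}\label{IdempotentLemma}
Let $z\in L$ with $z_R\in B_R$. Then $\varepsilon\in K[z]$ in each of the following cases.

i) We have $t^jz_P\in B_P^{\times}$ for some $j\geq1$.

ii) We have $z_P=0$ and $z_R\in B_R^{\times}$.

\noindent If i) holds and $K[z_P]=L_P$, then $K[z]$ contains $L_P\times\{0\}$.
\end{lem}

\begin{proof}
The inverse of a unit $a$ of a finite $K$-algebra is a polynomial in $a$ over $K$, as one sees from an equation of integral dependence for $a^{-1}$.

In case i), choose a monic polynomial $F\in\hat A[T]$ of degree $n\geq1$ with $F(z_R)=0$. Since $z_P^{-1}\in tB_P$, we have $F(z_P)\in z_P^n(1+tB_P)$. So $a=F(z_P)$ is a unit of $L_P$, and $F(z)=(a,0)$. Writing $a^{-1}=G(a)$ with $G\in K[T]$, we get $\varepsilon=F(z)G(F(z))$. In case ii), write $z_R^{-1}=G(z_R)$. Then $\varepsilon=1-zG(z)$. The last assertion follows from the identity $\varepsilon H(z)=(H(z_P),0)$ for $H\in K[T]$.
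\end{proof}

\subsection{Five triangular substitutions}

A \emph{triangular substitution over $K$} replaces a pair $(a,b)\in L^2$ by $(a+F(b),b)$ or by $(a,b+F(a))$, where $F\in K[T]$.

\begin{prop}\label{FormalProp}
There is a sequence of five triangular substitutions over $K$ which transforms $(u,v)$ into the pair $(\hat u,\hat v)$ given by
\[
\hat u=(0,u_R)\in\hat B,\qquad \hat v=(s,v_R)\in\hat B.
\]
\end{prop}

\begin{proof}
Each substitution will add an element of $L_P\times\{0\}$ to one member of the current pair $(a,b)$. So $a_R=u_R$ and $b_R=v_R$ at every stage. The other components take the following values.
\[
\begin{array}{c|c|c}
\text{after step} & a_P & b_P\\ \hline
0 & u_P & t^{-1}s\\
1 & u_P & t^{-2}+t^{-1}s\\
2 & t^{-1}+s & t^{-2}+t^{-1}s\\
3 & t^{-1}+s & t^{-1}+s\\
4 & 0 & t^{-1}+s\\
5 & 0 & s
\end{array}
\]
In step 1 we add $t^{-2}\varepsilon$ to $b$. This element lies in $K[a]$ by \eqref{Units} and case i) of lemma \ref{IdempotentLemma}.

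In each of steps 2, 3 and 4, the member $z$ of the pair which is left unchanged satisfies $z_P=t^{-j}(1+ts)$ with $j=1$ or $j=2$. So case i) holds, and $K[z_P]=K[s]=L_P$ by \eqref{Monogenic}. By the lemma, we may add any element of $L_P\times\{0\}$ to the other member.

In step 5 we subtract $t^{-1}\varepsilon$ from $b$. At this stage $a=(0,u_R)$, so $\varepsilon\in K[a]$ by \eqref{Units} and case ii).
\end{proof}

\begin{prop}\label{AlgebraicProp}
There exist $u',v'\in B$ such that $A[t^{-1}][u',v']=A[t^{-1}][u,v]$ and
\[
(u',v')|_P=(0,tv)|_P,\qquad (u',v')|_R=(u,v)|_R.
\]
\end{prop}

\begin{proof}
The subgroups $t^n\hat A\subset K$ and $t^n\hat B\subset L$ make $K$ and $L$ into topological rings, and $K\to L$ is continuous. The subring $A[t^{-1}]$ is dense in $K$. The result of the five substitutions of proposition \ref{FormalProp} is given by polynomial expressions in $u$, $v$ and the finitely many coefficients of the substitutions. It therefore depends continuously on these coefficients. Replacing them by sufficiently close elements of $A[t^{-1}]$, we obtain $u',v'\in B[t^{-1}]$ whose images in $L$ satisfy
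\[
u'-\hat u\in t\hat B,\qquad v'-\hat v\in t\hat B.
\]
Triangular substitutions are invertible, so $A[t^{-1}][u',v']=A[t^{-1}][u,v]$.

If $b\in B$ and the image of $t^{-n}b$ in $L$ lies in $\hat B$, then $b$ vanishes in $\hat B/t^n\hat B=B/t^nB$, so that $t^{-n}b\in B$. Hence $u',v'\in B$. Their restrictions to $P$ and to $R$ are the reductions modulo $t$ of the components of $\hat u$ and $\hat v$.
\end{proof}

\begin{proof}[Proof of theorem \ref{CriterionThm}]
Let $B'=A[u',v']\subset B$, with $u',v'$ as above. We have to show that the finite $A$-module $N=B/B'$ is zero.

The morphism $(t,w,u,v):\{t\neq0\}\to(\A^1\setminus\{0\})\times\A^3$ is finite, because $(t,w)$ is. By a) it is a closed embedding. Thus $B[t^{-1}]=A[t^{-1}][u,v]=B'[t^{-1}]$, and $N$ is annihilated by a power of $t$.

Next consider the morphism $(w,u',v'):P\sqcup R\to\A^3$. On $R$ it coincides with $(w,u,v)$. This restriction is finite, and it is injective and unramified by a), since $t$ vanishes on the scheme $R$. So it is a closed embedding, and by b) its image is disjoint from the plane on which the second coordinate vanishes. On $P$ the morphism is $(w,0,tv)$, which by c) is a closed embedding into that plane. Hence $P\sqcup R\to\A^3$ is a closed embedding. This means that $B'\to B/tB$ is surjective, that is, $N=tN$. It follows that $N=0$.
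\end{proof}

\section{Embeddings of rational surfaces in $\A^4$}

We can now prove the main result.

\begin{thm}\label{MainThm}
Every smooth affine rational surface $X$ over $k$ admits a closed embedding in $\A^4$. The embedding can be chosen so that its first two coordinates define a finite morphism $X\to\A^2$.
\end{thm}

\noindent The functions $u$ and $v$ of theorem \ref{CriterionThm} will come from a plane model. To find $t$ and $w$ we need a form of Noether normalization in which one coordinate is prescribed along a curve.

\subsection{Finite projections with a prescribed coordinate}

\begin{lem}\label{NoetherLemma}
Let $X$ be an affine surface, let $\Sigma\subset X$ be a closed subscheme of dimension at most $1$, and let $t_0\in\OO(\Sigma)$. Then there is a finite morphism $(t,w):X\to\A^2$ with $t|_\Sigma=t_0$.
\end{lem}

\begin{proof}
Embed $X$ as a closed subvariety of some $\A^r$, and let $\bar X$ be its closure in $\PP^r$. Let $\delta$ be the linear form which defines the hyperplane at infinity. Every irreducible component of $X_\infty=\bar X\cap\{\delta=0\}$ is a curve, whereas the scheme-theoretic closure $\bar\Sigma$ of $\Sigma$ meets $X_\infty$ in a finite set. By prime avoidance, there is a form $G$ of positive degree $n$ in the homogeneous ideal of $\bar\Sigma$ which vanishes on no component of $X_\infty$. After replacing $G$ by a power, we may assume that $t_0$ is the restriction of $G_0/\delta^{n-1}$ for some form $G_0$ of degree $n-1$. Choose a linear form $\lambda$ with no zero on the finite set $X_\infty\cap\{G=0\}$.

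The forms $\delta^n$, $G+\delta G_0$ and $\lambda^n$ have no common zero on $\bar X$. They define a morphism $\bar X\to\PP^2$, which is finite since the pullback of $\OO(1)$ is ample. The preimage of the first standard chart is $X$. So $t=(G+\delta G_0)/\delta^n$ and $w=\lambda^n/\delta^n$ have the required properties.
\end{proof}

\subsection{Construction of the four coordinates}

\begin{para}\label{Curves}
By theorem \ref{ModelThm}, we may regard $X$ as an open subset of the blow-up of $\PP^2$ at distinct points $p_1,\ldots,p_m$. Let $\varphi:X\to\PP^2$ be the projection, and choose a point $q\notin\varphi(X)$. It is not one of the $p_i$. Choose two distinct lines through $q$ which meet $\varphi(X)$ and contain no $p_i$. We take coordinates in which these lines are $\{x_0=0\}$ and $\{x_1=0\}$, so that $q=[0:0:1]$. The closed curves
\[
P=\varphi^{-1}(\{x_0=0\}),\qquad D=\varphi^{-1}(\{x_1=0\}),\qquad E_i=\varphi^{-1}(p_i),\quad 1\leq i\leq m,
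\]
are smooth and pairwise disjoint.

The functions $u=x_1/x_0$ and $v=x_2/x_0$ are regular on $X\setminus P$, and the zero set of $u$ is $D$. On the neighborhood $X\setminus D$ of $P$, the function $u^{-1}$ generates the ideal of $P$. The function $\tau=v/u$ is regular there, and it restricts to an open embedding $P\hookrightarrow\A^1$. Since $X$ is affine, each $E_i$ is a proper open subset of a projective line. So we can also choose open embeddings $\tau_i:E_i\hookrightarrow\A^1$.
\end{para}

\begin{para}\label{ChoiceOfT}
Let $2P\subset X$ be the subscheme defined by the square of the ideal of $P$. We apply lemma \ref{NoetherLemma} to $\Sigma=2P\sqcup D\sqcup E_1\sqcup\cdots\sqcup E_m$. It gives a finite morphism $(t,w):X\to\A^2$ such that
\begin{equation}\label{Prescription}
t|_{2P}=u^{-1}|_{2P},\qquad t|_D=1,\qquad t|_{E_i}=\tau_i,\quad 1\leq i\leq m.
\end{equation}
By the first condition, $t-u^{-1}$ is a multiple of $u^{-2}$ near $P$. Thus $tu$ is regular on $X$ and equals $1$ on $P$. Therefore $tv=(tu)\tau$ is also regular on $X$, and it restricts to $\tau$ on $P$. Moreover $t$ generates the ideal of $P$ near $P$. So the zero scheme of $t$ is the disjoint union of $P$ and a closed subscheme $R$.
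\end{para}

\noindent Theorem \ref{MainThm} now follows from theorem \ref{CriterionThm} and the next proposition.

\begin{prop}
The functions $t,w,u,v$ satisfy conditions a), b) and c) of theorem \ref{CriterionThm}.
\end{prop}

\begin{proof}
On $X\setminus P$ the map $(u,v)$ is the restriction of the blow-up of $\A^2$ at the points $p_i$. If two distinct points have the same image, then they lie on the same curve $E_i$, and $t$ separates them because $\tau_i$ is injective. A nonzero tangent vector annihilated by $du$ and $dv$ is tangent to some $E_i$, and it is not annihilated by $dt$ because $\tau_i$ is an open embedding. This proves a).

The second condition in \eqref{Prescription} shows that $R\cap D=\emptyset$, so $u$ has no zero on $R$. As $tu=1$ on $P$, we get b).

Finally, $w|_P:P\to\A^1$ is finite, since $(t,w)$ is finite and $t$ vanishes on $P$. So $(w,\tau):P\to\A^2$ is finite. It is injective and unramified because $\tau|_P$ is an open embedding. Hence it is a closed embedding, which is c).
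\end{proof}

\begin{rem}
Rationality is used in an essential way. It provides two functions which are already injective on a dense open subset, and this leaves $t$ and $w$ almost free. The argument does not decide whether every smooth affine complex surface with $s_2(X)=0$ embeds in $\A^4$.
\end{rem}

\section{Equations of affine rational surfaces}

In this section we determine the shape of the equations of the embedded surfaces. We then consider families, and in particular the complements of plane curves.

\subsection{Determinantal equations}

Murthy \cite{Mu} proved that on a smooth affine surface over $k$ which is birationally ruled, every vector bundle of positive rank is the direct sum of a trivial bundle and a line bundle. For a surface which is already embedded in $\A^4$, the passage from this fact to equations is the standard construction of Serre \cite{Se}, which we include for completeness.

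\begin{thm}\label{EquationThm}
Let $X$ be a smooth affine rational surface over $k$. Then $\OO(X)\simeq S/I$, where $S$ is a polynomial ring in four variables over $k$ and $I$ is generated by the $2\times2$ minors of a $2\times3$ matrix with entries in $S$. The ideal $I$ can be generated by two elements if and only if $\omega_X$ is trivial.
\end{thm}

\begin{proof}
By theorem \ref{MainThm}, we can write $\OO(X)=S/I$. The ideal $I$ is a local complete intersection of height $2$. So it has projective dimension $1$, and
\[
\Ext^1_S(I,S)\simeq\Ext^2_S(S/I,S)\simeq H^0(X,\omega_X).
\]
By Murthy's theorem, $\omega_X\oplus\omega_X$ has a nowhere vanishing section. Thus $H^0(X,\omega_X)$ is generated by $r=2$ elements, and we may also take $r=1$ if $\omega_X$ is trivial. A system of $r$ generators defines an extension
\[
0\to S^r\to M\to I\to0
\]
for which the connecting map $\Hom_S(S^r,S)\to\Ext^1_S(I,S)$ is surjective. Hence $\Ext^1_S(M,S)=0$. Since $M$ is finitely generated of projective dimension at most $1$, it is projective. By the Quillen--Suslin theorem \cite{Qu,Su} it is free, of rank $r+1$.

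Let $J$ be the ideal of maximal minors of $S^r\to M\simeq S^{r+1}$. By the Hilbert--Burch theorem \cite[Theorem 20.15]{Ei}, in every local ring of $S$ we have $I=aJ$ for some element $a$. This element is a unit, as $I$ lies in no prime ideal of height $1$. So $I=J$. For $r=2$ this is the first assertion, and for $r=1$ it gives two generators. Conversely, a smooth complete intersection in $\A^4$ has trivial canonical sheaf by adjunction.
\end{proof}

\noindent A \emph{$\Q$-homology plane} is a smooth complex algebraic surface $X$ with $H_i(X,\Q)=0$ for all $i>0$. It is a \emph{homology plane} if the same holds with integer coefficients, for instance if $X$ is contractible.

\begin{cor}
Every $\Q$-homology plane admits a closed embedding in $\A^4_{\C}$. Every homology plane is a complete intersection of two hypersurfaces in $\A^4_{\C}$.
\end{cor}

\begin{proof}
These surfaces are affine by \cite{Fu}. They are rational by the work of Gurjar, Pradeep and Shastri, see \cite{GS,GP}. A homology plane has trivial Picard group \cite{Fu}, so its canonical sheaf is trivial. Theorems \ref{MainThm} and \ref{EquationThm} apply.
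\end{proof}

\subsection{Families of surfaces and complements of plane curves}

Since theorem \ref{MainThm} holds over every algebraically closed field, it applies to the geometric generic fibers of a family. This makes the embeddings uniform.

\begin{prop}\label{FamilyProp}
Let $T$ be a Noetherian scheme, and let $\mathcal X\to T$ be an affine morphism of finite type whose geometric fibers are smooth rational surfaces. Then there exist a surjective morphism of finite type $T'\to T$, with $T'$ affine, and a closed $T'$-embedding $\mathcal X\times_TT'\hookrightarrow\A^4_{T'}$.
\end{prop}

\begin{proof}
By Noetherian induction, it is enough to treat the case $T=\Spec(\Lambda)$ with $\Lambda$ a domain, and to find such a morphism $T'\to T$ whose image only contains a dense open subset. Let $\Omega$ be an algebraic closure of the fraction field of $\Lambda$, and let $b_1,\ldots,b_n$ generate the $\Lambda$-algebra $\mathcal B=\OO(\mathcal X)$. By theorem \ref{MainThm}, there are $f_1,\ldots,f_4\in\mathcal B\otimes_\Lambda\Omega$ and polynomials $H_j$ over $\Omega$ such that $b_j=H_j(f_1,\ldots,f_4)$ for all $j$. These elements, polynomials and identities are defined over a finitely generated $\Lambda$-subalgebra $\Lambda'\subset\Omega$. Then $\mathcal B\otimes_\Lambda\Lambda'$ has four generators over $\Lambda'$. The morphism $\Spec(\Lambda')\to T$ is dominant and of finite type, so its image contains a dense open subset.
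\end{proof}

\begin{cor}\label{PlaneCurveCor}
For every $d\geq1$ there is an integer $N$ with the following property. For every algebraically closed field $k$ and every nonzero form $F\in k[x_0,x_1,x_2]$ of degree $d$, there are forms $G_1,\ldots,G_4$ of degree $Nd$ such that
\[
\left(\frac{G_1}{F^N},\ldots,\frac{G_4}{F^N}\right):\PP^2\setminus\{F=0\}\longrightarrow\A^4
\]
is a closed embedding. If $F$ is irreducible and $d\neq1,3$, then $\PP^2\setminus\{F=0\}$ has no closed embedding in $\A^3$.
\end{cor}

\begin{proof}
We apply proposition \ref{FamilyProp} to the complement of the universal curve over the $\Z$-scheme $T$ of nonzero forms of degree $d$. The four coordinates of the embedding over $T'$ have a common denominator $F^N$, and every $k$-point of $T$ lifts to a $k$-point of $T'$. This proves the first assertion.

If $F$ is irreducible and $X=\PP^2\setminus\{F=0\}$, then $\Pic(X)\simeq\Z/d\Z$ is generated by $\OO(1)$, and $\omega_X=\OO(-3)|_X$. For $d\neq1,3$ this sheaf is nontrivial, whereas a smooth closed surface in $\A^3$ has trivial canonical sheaf.
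\end{proof}

\end{document}
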